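\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bR}{\mathbb R}\newcommand{\bT}{\mathbb T}\newcommand{\bE}{\mathbb E}
\newcommand{\bra}{\langle}\newcommand{\ket}{\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\adj}{adj}\DeclareMathOperator{\spec}{spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Quantum Kicked Rotor at a Prescribed Irrational Period}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quantum kicked rotor is the standard model for the suppression of classical diffusion by interference. We consider it for an arbitrary real analytic kick, of any strength, and a prescribed period $\tau$. If $\tau/2\pi$ is irrational, we prove that the spectrum is purely singular for every quasimomentum. If $\tau/2\pi$ is Diophantine, for instance a quadratic irrational, the energy grows at most like a power of $\log t$ for every quasimomentum, and dynamical localization holds for all quasimomenta outside a set of Hausdorff dimension zero. The kicked particle on the line is dynamically localized at every Diophantine period.
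\end{abstract}

\section{Introduction}

We first define the operators and then recall where they come from. Fix $\tau>0$ and a real valued, real analytic, $2\pi$-periodic function $V(\theta)=\sum_k\widehat V(k)e^{ik\theta}$. Let $(e_n)$ be the canonical basis of $l^2(\bZ)$, write $A(m,n):=\bra e_m,Ae_n\ket$, and let $Xe_n:=ne_n$. Through Fourier series, multiplication by $V$ acts on $l^2(\bZ)$ as the matrix $\widehat V(m-n)$. For $\beta\in\bR/2\pi\bZ$ define the unitary operator
\[
U=U_\beta:=D_\beta K,\qquad K:=e^{-iV},\quad D_\beta:=e^{-i\varphi_\beta(X)},\quad \varphi_\beta(n):=\frac{\tau n^2}2+\beta n .
\]
The usual choice is $V=\kappa\cos\theta$. No smallness is assumed anywhere. Put $\omega:=\tau/2\pi$. We call $\omega$ \emph{Diophantine of exponent} $\nu\ge1$ if $\dist(k\omega,\bZ)\ge ck^{-\nu}$ for some $c>0$ and all $k\ge1$. Quadratic irrationals have $\nu=1$.

The operator $U_0$ is the evolution over one period of a rotor with angular momentum $X$ which receives a kick at regular intervals. The corresponding classical system is the standard map, whose momentum is observed to diffuse for large kicks. Casati, Chirikov, Izrailev and Ford \cite{ccif} found numerically that the quantum energy $\|XU_0^t\psi\|^2$ stops growing. Fishman, Grempel and Prange \cite{fgp} explained this by an analogy with Anderson localization. In the cold atom experiments \cite{mrb} the particle moves on a line, and the evolution is
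\begin{equation}\label{eq:line}
\mathcal U:=e^{-i\tau p^2/2}e^{-iV}\quad\hbox{on }L^2(\bR),\qquad p:=-i\frac{d}{d\theta}.
\end{equation}
Splitting the momentum as $n+b$ with $b\in[0,1)$ turns $\mathcal U$ into the direct integral of the operators $e^{-i\tau b^2/2}U_{\tau b}$. For this reason $\beta$ is called the quasimomentum.

The behavior depends on the arithmetic of $\omega$. Rational values produce resonances, with absolutely continuous spectrum and quadratic growth of the energy \cite{is}. Casati and Guarneri \cite{cg} showed that continuous spectrum survives at some irrational values, and De Bi\`evre and Forni \cite{df} that the growth exponent of the energy is still $2$ for Baire generic periods. Two questions about individual periods arise. Can an irrational period carry absolutely continuous spectrum? Does localization hold, for large kicks, at a given period such as a quadratic irrational? The second is singled out in \cite{df} as the main open problem on the model.

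Localization was proved by Bourgain \cite{b} for small kicks and most periods; see also \cite{j}, and \cite{sy} for the related operator with tangent potential. The closest work to ours is the recent paper of Shi and Wen \cite{sw}. Using the Cayley transform and Weyl sums, they obtain Anderson localization at all couplings for Lebesgue almost every pair of parameters. Statements of this type do not decide what happens at a given period, and we know of no earlier answer to either question for large kicks. For skew-shift CMV matrices and electric walks, which have $2\times2$ transfer matrices, see \cite{kr,cw}.

We start from the mechanism by which Asch, Bourget and Joye \cite{abj} compute the mean Lyapunov exponent of the Chalker--Coddington model. A rotation of the spectral parameter can be absorbed in uniformly distributed phases. Hence growth rates do not depend on the spectral parameter, the density of states is flat, and the logarithmic potential in the Thouless formula vanishes. Here the equidistribution of $\varphi_\beta(n)$ plays the role of the random phases. Their proof that the \emph{smallest} exponent is positive needs independence and finitely many channels, and we have neither. We replace it by two steps. First, a ballistic mode would force a certain analytic function of the quasimomentum to vanish, and the invertibility of a Toeplitz operator forbids this. Second, the invariance under rotations upgrades the absence of ballistic transport to exponential decay of the Green function.

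Several familiar ideas enter these steps. They are Herman's subharmonicity argument \cite{h}, the link between transport and absence of reflection \cite{ko,brs}, and the imaginary gauge of Hatano and Nelson \cite{hn}. Cramer's rule is used in the manner of \cite{bj}, transport is bounded through complex energies as in \cite{dt}, and double resonances are removed as in \cite{bg}.

The paper is arranged as follows. Sections \ref{sec:basic}, \ref{sec:interval} and \ref{sec:phases} contain preliminaries. The two steps just described occupy sections \ref{sec:velocity} and \ref{sec:green}, and section \ref{sec:thouless} gives the Thouless formula. In section \ref{sec:singular} we answer the first question: for every irrational $\omega$ and every $\beta$ the spectrum is singular (theorem \ref{thm:singular}). There we also bound the energy by a power of $\log t$ for every Diophantine $\omega$ and every $\beta$ (theorem \ref{thm:log}). In section \ref{sec:loc} we answer the second question for all $\beta$ outside a set of dimension zero (theorem \ref{thm:loc}), and without exception for the operator (\ref{eq:line}) (corollary \ref{cor:line}). For the single value $\beta=0$ we obtain the logarithmic bound, but we do not prove that the energy is bounded.

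\section{Basic properties of the model}\label{sec:basic}

Throughout the paper \emph{$\omega$ is irrational}. The unit circle is $\bT$ and $dl$ is its normalized Lebesgue measure. The symbol $\bE$ denotes the uniform average over $\beta$, and also over $z\in\bT$ when this variable is present. The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. Constants $C,c>0$ depend only on $V$ and $\tau$, unless an index says otherwise.

Let $Se_n:=e_{n+1}$. Since $\varphi_\beta(m+n)=\varphi_{\beta+n\tau}(m)+\varphi_\beta(n)$, we have
\begin{equation}\label{eq:cov}
S^{-n}U_\beta S^n=e^{-i\varphi_\beta(n)}U_{\beta+n\tau}.
\end{equation}
The operator $U$ preserves the domain of $X$, and the velocity
\begin{equation}\label{eq:v}
v:=U^*XU-X=K^*XK-X=-V'
\end{equation}
is bounded, commutes with $S$, and satisfies $v(0,0)=0$.

Choose $\sigma>0$ with $\sum_k|\widehat V(k)|e^{4\sigma|k|}<\infty$. Let $\widetilde V$ be a self-adjoint matrix with $|\widetilde V(m,n)|\le|\widehat V(m-n)|$, and let $w:\bZ\to\bR$ have Lipschitz constant $b\le4\sigma$. Schur's test gives $\|e^{w}\widetilde Ve^{-w}-\widetilde V\|\le Cb$. As $\widetilde V$ generates a unitary group, it follows that
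\begin{equation}\label{eq:weight}
\|e^{w}e^{-is\widetilde V}e^{-w}\|\le e^{Cb}\qquad(|s|\le1).
\end{equation}
Products with unbounded weights are understood entry by entry.

\section{Restriction to an interval}\label{sec:interval}

Let $\Lambda\subset\bZ$ be a finite interval or a half line, with projection $\chi_\Lambda$. Define
\[
V^\Lambda:=\chi_\Lambda V\chi_\Lambda+\chi_{\Lambda^c}V\chi_{\Lambda^c},\qquad K^\Lambda:=e^{-iV^\Lambda},\qquad U^\Lambda:=D_\beta K^\Lambda,\qquad R:=U-U^\Lambda .
\]
The restriction of $U^\Lambda$ to $l^2(\Lambda)$ is a unitary $U_\Lambda$, with Green function $G_\Lambda(z;x,y):=(z-U_\Lambda)^{-1}(x,y)$. Let $d(n)$ be the distance from $n$ to the one or two half integers which separate $\Lambda$ from its complement.

\begin{lemma}\label{lem:cut}
Uniformly in $\Lambda$ and $\beta$,
\[
|R(m,n)|=|(K-K^\Lambda)(m,n)|\le Ce^{-2\sigma(d(m)+d(n)+|m-n|)} .
\]
In particular
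\begin{equation}\label{eq:Rsum}
\sum_{m,n}|R(m,n)|\,e^{\sigma d(m)+\sigma|m-n|}\le C .
\end{equation}
\end{lemma}

\begin{proof}
If $(V-V^\Lambda)(m,n)\ne0$, a cut lies between $m$ and $n$, so that $d(m)+d(n)\le|m-n|$. Thus $e^{4\sigma d}(V-V^\Lambda)e^{4\sigma d}$ is bounded. Duhamel's formula
\[
K-K^\Lambda=-i\int_0^1e^{-isV}(V-V^\Lambda)e^{-i(1-s)V^\Lambda}\,ds
\]
and (\ref{eq:weight}) with $w=\pm4\sigma d$ give the bound $Ce^{-4\sigma(d(m)+d(n))}$. The choice $w=\pm4\sigma X$ in (\ref{eq:weight}) gives the bound $Ce^{-4\sigma|m-n|}$. Take the geometric mean of the two.
\end{proof}

\section{Equidistribution of the phases}\label{sec:phases}

For $|\xi|\le\sigma$ put $Y:=e^{\xi X}Ue^{-\xi X}$ and $Y_\Lambda:=e^{\xi X}U_\Lambda e^{-\xi X}$. Both are bounded by $C$, because of (\ref{eq:weight}). The \emph{degree} of a word $\mathcal W$ in $Y,Y^*$ is the number of letters $Y$ minus the number of letters $Y^*$. The next lemma is our substitute for the rotation invariance of the random phases in \cite{abj}.

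\begin{lemma}\label{lem:words}
If $\mathcal W$ has degree $k$, then
\[
\lim_{|\Lambda|\to\infty}\frac1{|\Lambda|}\tr\mathcal W(Y_\Lambda)=\delta_{k,0}\,\bE\bra e_0,\mathcal W(Y)e_0\ket ,
\]
uniformly in $\beta$ and in the position of $\Lambda$.
\end{lemma}

\begin{proof}
By (\ref{eq:Rsum}) we have $\|e^{\xi X}Re^{-\xi X}\|_1\le C$. Replace the letters one at a time and use (\ref{eq:cov}), which also holds for $Y$. This gives
\begin{equation}\label{eq:trace}
\tr\mathcal W(Y_\Lambda)=\sum_{n\in\Lambda}e^{-ik\varphi_\beta(n)}f(\beta+n\tau)+O_{\mathcal W}(1),\qquad f(\beta):=\bra e_0,\mathcal W(Y_\beta)e_0\ket .
\end{equation}
The function $f$ is continuous, so we may approximate it uniformly by trigonometric polynomials. For $k=0$ we are left with geometric sums. For $k\ne0$, van der Corput's inequality \cite{kn} gives, for all $b\in\bR$ and $1\le H\le|\Lambda|$,
\begin{equation}\label{eq:vdc}
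\Big|\frac1{|\Lambda|}\sum_{n\in\Lambda}e^{-ik\tau n^2/2+ibn}\Big|^2\le\frac CH+\frac C{H|\Lambda|}\sum_{h=1}^H\frac1{\dist(kh\omega,\bZ)} .
\end{equation}
Let $|\Lambda|\to\infty$ and then $H\to\infty$.
\end{proof}

\section{Vanishing of the asymptotic velocity}\label{sec:velocity}

\begin{theorem}\label{thm:velocity}
$\displaystyle\lim_{t\to\infty}t^{-2}\,\bE\|XU_\beta^te_0\|^2=0$.
\end{theorem}

Let $\chi_+$ and $\chi_-$ be the projections on $n\ge0$ and on $n<0$. Define
\[
B:=e^{-\sigma|X|},\qquad J:=U^*\chi_+U-\chi_+=K^*[\chi_+,K].
\]
The operator $J$ measures the current through the origin. For $z\in\bT$ and $0<\rho<1$ define also
\begin{equation}\label{eq:A}
A:=\chi_+(1-\rho zU)+\bar zD_\beta^*\,\chi_-(zU-\rho).
\end{equation}
The equation $A\psi=0$ describes a wave which is amplified on the left and damped on the right. A mode moving to the right nearly solves it.

\begin{proof}
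The proof rests on three lemmata which are stated below. Lemma \ref{lem:P} provides projections $P=P_\beta$ which commute with $U_\beta$. By that lemma and lemma \ref{lem:flux}, it suffices to show that $g(\beta):=\tr(P_\beta J)$ vanishes almost everywhere. Put
\[
\Pi:=\sum_{t\in\bZ}\rho^{|t|}(zU)^tP .
\]
Lemma \ref{lem:flux} gives $\tr(\Pi J)=g$, and therefore $|g|\le C\|B\Pi B\|_2$. Comparing coefficients, we find
\begin{align*}
(1-\rho zU)\Pi&=(1-\rho^2)\sum_{t\le0}\rho^{|t|}(zU)^tP,\\
(zU-\rho)\Pi&=(1-\rho^2)\sum_{t\ge1}\rho^{t-1}(zU)^tP .
\end{align*}
Parseval's identity in $z$ yields
\[
\frac{\bE\|A\Pi B\|_2^2}{(1-\rho^2)^2}=\sum_{t\le0}\rho^{2|t|}\,\bE\|\chi_+U^tPB\|_2^2+\sum_{t\ge1}\rho^{2t-2}\,\bE\|\chi_-U^tPB\|_2^2 .
\]
By (\ref{eq:escape}) the right side is $o((1-\rho)^{-1})$ as $\rho\to1$. Hence $(1-\rho)^{-1/2}\|A\Pi B\|_2$ tends to zero in probability. Lemma \ref{lem:apriori} now gives
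\[
|g|\le C\,\big((1-\rho)^{1/2}\alpha_\rho\big)\,\big((1-\rho)^{-1/2}\|A\Pi B\|_2\big)\longrightarrow0
\]
in probability. Since $g$ does not depend on $\rho$, it vanishes almost everywhere.
\end{proof}

\begin{lemma}\label{lem:P}
There is a measurable family of orthogonal projections $P_\beta$ which commute with $U_\beta$ and satisfy $S^{-1}P_\beta S=P_{\beta+\tau}$, for almost every $\beta$, such that
\begin{equation}\label{eq:escape}
\lim_{t\to\pm\infty}\bE\|\chi_\mp U^tPB\|_2^2=0 .
\end{equation}
If $\bE\bra e_0,Pve_0\ket=0$, then theorem \ref{thm:velocity} holds.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the algebra of bounded measurable families $F_\beta$ with $S^{-1}F_\beta S=F_{\beta+\tau}$ almost everywhere. It acts on $\mathfrak H:=L^2(d\beta/2\pi;l^2(\bZ))$. Give it the scalar product $(F,F'):=\bE\bra Fe_0,F'e_0\ket$.

If a family is covariant in this sense up to a scalar phase, then $\bE|F(m,n)|^2$ depends only on $m-n$. Thus $\bE\|Fe_n\|^2$ is independent of $n$ and equals $\bE\|F^*e_0\|^2$. Applying this to $FU$ and to $F$ shows that the bijection $\Phi(F):=U^*FU$ of $\mathcal M$ is isometric.

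By (\ref{eq:v}), for $t\neq0$,
\[
U^{-t}\frac XtU^t=\frac Xt+v_t,\qquad v_t:=\frac1t\sum_{s=0}^{t-1}\Phi^s(v),\quad v_{-t}:=\frac1t\sum_{s=1}^t\Phi^{-s}(v)\quad(t>0).
\]
By von Neumann's ergodic theorem, $v_t$ has the same limit for $t\to+\infty$ and for $t\to-\infty$ in the completion of $\mathcal M$. The $v_t$ are uniformly bounded. So they converge strongly on $\mathfrak H$ to a self-adjoint $v_\infty\in\mathcal M$, which commutes with $U$. Define $P:=1_{(0,\infty)}(v_\infty)$.

The operators $X/t+v_t$ converge to $v_\infty$ on the domain of $X$, which is a common core. Therefore $f(X/t+v_t)\to f(v_\infty)$ strongly for bounded continuous $f$ \cite[Theorems VIII.25 and VIII.20]{rs}. Choose $f$ with $1_{(-\infty,0]}\le f\le1_{(-\infty,\varepsilon]}$. Then $\chi_\mp\le f(X/t)$ for $\pm t>0$, so for $\psi\in\mathfrak H$
\[
\limsup_{t\to\pm\infty}\|\chi_\mp U^tP\psi\|\le\|f(v_\infty)P\psi\|\le\|1_{(0,\varepsilon]}(v_\infty)\psi\| .
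\]
The right side tends to zero with $\varepsilon$. Taking $\psi=e_n$ and summing with the weights $e^{-2\sigma|n|}$ proves (\ref{eq:escape}).

Finally, $1$ and $P$ are fixed by $\Phi$. Hence $(1,v_\infty)=(1,v)=0$ and $(P,v_\infty)=(P,v)$, which gives $\bE\bra e_0,|v_\infty|e_0\ket=2(P,v)$. If this number is zero, then $v_\infty e_0=0$ almost everywhere, and $t^{-2}\bE\|XU^te_0\|^2=\bE\|v_te_0\|^2\to0$.
\end{proof}

\begin{lemma}\label{lem:flux}
We have $J=BJ'B$ with $\|J'\|_2\le C$. Moreover $\bE\tr(PJ)=\bE\bra e_0,Pve_0\ket$, and $\tr(PU^tJ)=0$ for all $t\ne0$ and almost every $\beta$.
\end{lemma}

\begin{proof}
Write $K^0:=K^\Lambda$ for $\Lambda=\{n\ge0\}$. Then $J=K^*[\chi_+,K-K^0]$. Lemma \ref{lem:cut} and the bound $|K(m,n)|\le Ce^{-4\sigma|m-n|}$ give $|J(m,n)|\le Ce^{-2\sigma(|m|+|n|)}$, which is the first claim.

Since $K$ commutes with $S$,
\[
\sum_nJ(n+k,n)=\sum_j\overline{K(j,k)}K(j,0)\sum_n(1_{n+j\ge0}-1_{n\ge0})=(K^*XK)(k,0)=v(k,0).
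\]
By covariance $\bE P(n,n+k)=\bE P(0,k)$. So $\bE\tr(PJ)=\sum_k\bE P(0,k)v(k,0)$, which is the second claim.

Let $g_t(\beta):=\tr(P_\beta U_\beta^tJ)$, and let $\pi_0$ be the projection on $e_0$. We have $J-SJS^{-1}=U^*\pi_0U-\pi_0$, and $PU^t$ commutes with $U$. Thus $g_t=\tr(S^{-1}PU^tSJ)$, and (\ref{eq:cov}) gives
\[
g_t(\beta)=e^{-it(\tau/2+\beta)}g_t(\beta+\tau).
\]
The moduli of the Fourier coefficients of the bounded function $g_t$ are therefore $t$-periodic. For $t\ne0$ they must all vanish.
\end{proof}

\begin{lemma}\label{lem:apriori}
There are functions $\alpha_\rho(z,\beta)\ge0$ such that, for almost every $(z,\beta)$,
\[
\|B\psi\|\le\alpha_\rho\|A\psi\|\qquad(\psi\in l^2(\bZ)),
\]
and such that the family $(1-\rho)^{1/2}\alpha_\rho$, $0<\rho<1$, is bounded in probability.
\end{lemma}

The proof is given in Appendix 1.

\section{Decay of the Green function}\label{sec:green}

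We now turn theorem \ref{thm:velocity}, which concerns an average, into a bound valid for every $\beta$ and every spectral parameter.

\begin{theorem}\label{thm:cofactor}
There are an integer $T\ge32/\sigma$ and numbers $\delta\in(0,1)$, $N_0$ with the following property. For all $\beta$, all intervals with $N_0\le|\Lambda|<\infty$, all $z\notin\spec U_\Lambda$ with $\dist(z,\bT)\le\delta$, and all $x,y\in\Lambda$,
\[
|\det(z-U_\Lambda)|\,|G_\Lambda(z;x,y)|\le\exp\frac{2|\Lambda|-32|x-y|}T .
\]
\end{theorem}

\begin{proof}
Take $\xi=\pm32/T$ in the definition of $Y$ and treat both signs together.

\emph{Step 1: choice of $T$.} Let $q_y:=|U^T(y,0)|^2$ and $m_T:=T^{-2}\sum_yy^2q_y$. We have $\|Y^Te_0\|^2=\sum_ye^{2\xi y}q_y$. The terms with $|y|\le T/64$ contribute at most $e$. By the inequalities of Cauchy--Schwarz and Chebyshev, the others contribute at most
\[
64\,m_T^{1/2}\,\|e^{2\xi X}Ue^{-2\xi X}\|^T\le Cm_T^{1/2}.
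\]
Here $C$ is independent of $T$, by (\ref{eq:weight}) and because $|\xi|T=32$. Theorem \ref{thm:velocity} allows us to fix $T$ so that $\bE\|Y^Te_0\|^2<3$. By lemma \ref{lem:words}, $\|Y_\Lambda^T\|_2^2\le3|\Lambda|$ for all sufficiently long intervals.

\emph{Step 2: an average over roots of unity.} For $\zeta\in\bT$ put
\[
F_\Lambda(\zeta):=\frac1{|\Lambda|}\log\det\big(|\zeta-Y_\Lambda|+\delta\big).
\]
Write $\zeta-Y_\Lambda=O_\zeta|\zeta-Y_\Lambda|$ with $O_\zeta$ unitary. Then $|\det(\zeta-Y_\Lambda+\delta O_\zeta)|=e^{|\Lambda|F_\Lambda(\zeta)}$. The product
\[
\Xi:=\prod_{\zeta^T=1}(\zeta-Y_\Lambda+\delta O_\zeta),
\]
taken in any order, differs from $\pm(1-Y_\Lambda^T)$ by at most $C_T\delta$ in norm. By the inequality of arithmetic and geometric means,
\[
|\det\Xi|^{1/|\Lambda|}\le|\Lambda|^{-1/2}\|\Xi\|_2\le1+\sqrt3+C_T\delta .
\]
Fix $\delta$ so that the right side is at most $3$. Then $\sum_{\zeta^T=1}F_\Lambda(\zeta)\le\log3$.

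\emph{Step 3: independence of the spectral parameter.} We have $|\zeta-Y_\Lambda|^2=1-\bar\zeta Y_\Lambda-\zeta Y_\Lambda^*+Y_\Lambda^*Y_\Lambda$. In a polynomial of this matrix, a word of degree $k$ carries the factor $\bar\zeta^k$. Approximate $s\mapsto\log(\sqrt s+\delta)$ uniformly by polynomials and apply lemma \ref{lem:words}. It follows that $F_\Lambda(\zeta)$ converges to a constant independent of $\zeta$, uniformly in $\zeta$, $\beta$ and the position of $\Lambda$. By step 2 this constant is at most $(\log3)/T<2/T$.

\emph{Step 4: Cramer's rule.} Let $|z-\zeta|\le\delta$ with $\zeta\in\bT$. The singular values satisfy $s_j(z-Y_\Lambda)\le s_j(\zeta-Y_\Lambda)+\delta$. The norm of the adjugate matrix is the product of all singular values but the smallest. Hence, for $|\Lambda|\ge N_0$,
\[
\|\adj(z-Y_\Lambda)\|\le\delta^{-1}e^{|\Lambda|F_\Lambda(\zeta)}\le e^{2|\Lambda|/T}.
\]
The $(x,y)$ entry of this adjugate is $e^{\xi(x-y)}\det(z-U_\Lambda)G_\Lambda(z;x,y)$. Choose the sign of $\xi$ to be that of $x-y$.
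\end{proof}

From now on $T$, $\delta$ are fixed and $\gamma:=1/(2T)$. For an integer $N\ge N_0$ we use the three intervals
\[
\Lambda_0:=[-N,N],\qquad\Lambda_+:=[2N,7N],\qquad\Lambda_-:=-\Lambda_+ .
\]
Each has between $2N$ and $6N$ points.

\begin{defi}
Let $\Lambda$ be one of these intervals. A point $z$ is \emph{good for} $\Lambda$ if $\dist(z,\bT)\le\delta$ and $|\det(z-U_\Lambda)|\ge e^{-N/T}$. The set of good points in $\bT$ is denoted by $Z(\Lambda)$.
\end{defi}

\begin{corollary}\label{cor:good}
Let $x\in\Lambda$ with $d(x)\ge N/2$. Then
\begin{equation}\label{eq:good}
\sum_{m\in\Lambda,\ n\in\bZ}\ \sup_{z\ \rm good}|G_\Lambda(z;x,m)|\,|R(m,n)|\le Ce^{-3N/T}.
\end{equation}
If $E$ is the spectral resolution of $U$ and $\phi\in l^2(\bZ)$, the total variation of $\mu_x^\phi:=\bra e_x,E(\cdot)\phi\ket$ satisfies
\begin{equation}\label{eq:measure}
|\mu_x^\phi|(Z(\Lambda))\le Ce^{-3N/T}\|\phi\| .
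\end{equation}
\end{corollary}

\begin{proof}
Since $|x-m|\ge N/2-d(m)$, theorem \ref{thm:cofactor} gives, for good $z$,
\[
|G_\Lambda(z;x,m)|\le e^{(13N-32|x-m|)/T}\le e^{-3N/T}e^{\sigma d(m)} .
\]
Together with (\ref{eq:Rsum}) this proves (\ref{eq:good}).

Each measure $\mu_n^\phi$ has total variation at most $\|\phi\|$, and $z\mu_m^\phi=\sum_nU(m,n)\mu_n^\phi$, the series converging in total variation. For $m\in\Lambda$ this identity reads
\[
\sum_{n\in\Lambda}(z-U_\Lambda)(m,n)\,\mu_n^\phi=\sum_{n\in\bZ}R(m,n)\,\mu_n^\phi .
\]
Restrict it to $Z(\Lambda)$, multiply by $G_\Lambda(z;x,m)$, sum over $m$ and use (\ref{eq:good}).
\end{proof}

\section{Thouless formula and the density of states}\label{sec:thouless}

It remains to find good points. As in \cite{abj}, the density of states is $dl$, and its potential $\int\log|z-x|\,dl(x)=\log^+|z|$ vanishes on $\bT$. Let $\disc(\Lambda)$ be the supremum, over all arcs $I\subset\bT$, of the absolute difference between $l(I)$ and the proportion of eigenvalues of $U_\Lambda$ in $I$.

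\begin{propo}[Thouless formula]\label{pro:thouless}
\begin{enumerate}
\item For every $\beta$, $|\Lambda|^{-1}\log|\det(z-U_\Lambda)|\to0$ in $L^2(\bT,dl)$ as $|\Lambda|\to\infty$.
\item Let $0<a<1$, let $\Lambda$ be one of $\Lambda_0,\Lambda_\pm$, and assume
\begin{equation}\label{eq:regular}
N^a\disc(\Lambda)\le\frac1{36T}.
\end{equation}
Then every $z$ with $\dist(z,\bT)\le\delta$ and $\dist(z,\spec U_\Lambda)\ge e^{-N^a}$ is good for $\Lambda$.
\end{enumerate}
\end{propo}

\begin{proof}
1. The Fourier series of $\log|z-x|$ shows that the squared norm in question equals $\frac12\sum_{t\ge1}t^{-2}|\Lambda|^{-2}|\tr U_\Lambda^t|^2$. This tends to zero by lemma \ref{lem:words} and dominated convergence.

2. Let $r:=e^{-N^a}$ and $h(x):=\log\max(|z-x|,r)$ for $x\in\bT$. Then $\int h\,dl\ge0$, and the variation of $h$ is at most $2\log(3/r)\le6N^a$. Koksma's inequality \cite{kn} bounds the difference between $\int h\,dl$ and the mean of $h$ over the eigenvalues by the variation times the discrepancy. Hence
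\[
\log|\det(z-U_\Lambda)|=\tr h(U_\Lambda)\ge-6N\cdot6N^a\disc(\Lambda)\ge-N/T .\qedhere
\]
\end{proof}

\begin{propo}\label{pro:disc}
\begin{enumerate}
\item If $\omega$ is Diophantine of exponent $\nu$, then (\ref{eq:regular}) holds with $a=1/(6\nu)$ for the three intervals, all $\beta$, and all $N$ beyond a threshold independent of $\beta$.
\item For any irrational $\omega$ and almost every $\beta$, (\ref{eq:regular}) holds with $a=1/6$ for the three intervals and all sufficiently large $N$ of the form $2^j$.
\end{enumerate}
\end{propo}

The proof is given in Appendix 2.

\section{Singular spectrum and logarithmic transport}\label{sec:singular}

The two theorems of this section have no exceptional quasimomenta. In particular they apply to the rotor $U_0$.

\begin{theorem}\label{thm:singular}
Let $V$ be real analytic and $\tau/2\pi$ irrational. For every $\beta$, the operator $U_\beta$ has no absolutely continuous spectrum.
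\end{theorem}

\begin{proof}
Let $\mu$ be the spectral measure of some $e_x$, and let $N\to\infty$. By (\ref{eq:measure}), $\mu(Z(\Lambda_0))\to0$. By the first part of proposition \ref{pro:thouless}, $l(\bT\setminus Z(\Lambda_0))\to0$. Therefore
\[
\mu_{ac}(\bT)\le\mu(Z(\Lambda_0))+\mu_{ac}(\bT\setminus Z(\Lambda_0))\to0 .\qedhere
\]
\end{proof}

\begin{remark}
For analytic kicks, the continuous spectrum found at irrational periods in \cite{cg,df} is thus singular continuous.
\end{remark}

\begin{theorem}\label{thm:log}
Let $V$ be real analytic and $\tau/2\pi$ Diophantine of exponent $\nu$. For every $\beta$ and $|t|\ge2$,
\[
|U_\beta^t(x,y)|\le Ce^{-\gamma|x-y|}\qquad\hbox{whenever }|x-y|\ge1+(\log|t|)^{6\nu}.
\]
Consequently, if $\sum_x(1+|x|)|\psi(x)|<\infty$, then $\|XU_\beta^t\psi\|^2\le C_\psi(\log|t|)^{12\nu}$.
\end{theorem}

\begin{proof}
By (\ref{eq:cov}) and by taking adjoints, we may assume $x=0$ and $t>0$. Bounded values of $|y|$ are absorbed in $C$. Put $N:=|y|-1$, $a:=1/(6\nu)$ and $r:=e^{-N^a}$, so that $t\le1/r$ and, for large $N$, $r\le\delta$.

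By propositions \ref{pro:thouless} and \ref{pro:disc}, every point of the circle $|z|=1+r$ is good for $\Lambda_0$. As $y\notin\Lambda_0$, the resolvent identity gives
\[
(z-U)^{-1}(0,y)=\sum_{m\in\Lambda_0,\ n\in\bZ}G_{\Lambda_0}(z;0,m)\,R(m,n)\,(z-U)^{-1}(n,y).
\]
By (\ref{eq:good}) its modulus is at most $Ce^{-3N/T}/r$. Insert this in $U^t=\frac1{2\pi i}\oint z^t(z-U)^{-1}dz$ and use $(1+r)^t\le e$. We obtain $|U^t(0,y)|\le Ce^{N^a-3N/T}\le Ce^{-\gamma|y|}$.

It follows that $\|XU^te_x\|\le|x|+C(\log|t|)^{6\nu}$. The triangle inequality gives the last claim.
\end{proof}

\section{Localization}\label{sec:loc}

Define the eigenfunction correlator
\[
Q_\beta(x,y):=|\mu_x^{e_y}|(\bT)=\sup_{f\in C(\bT),\ |f|\le1}|f(U_\beta)(x,y)| .
\]
It is symmetric in $x,y$, lower semicontinuous in $\beta$, and $\sup_t|U_\beta^t(x,y)|\le Q_\beta(x,y)\le1$.

\begin{theorem}\label{thm:loc}
Let $V$ be real analytic and $\tau/2\pi$ irrational. There is a set $\mathcal E$ of Lebesgue measure zero such that, for $\beta\notin\mathcal E$:
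\begin{enumerate}
\item $Q_\beta(x,y)\le C_\beta e^{-\gamma|y|}$ whenever $|y|\ge12|x|$. In particular $\sup_t\||X|^sU_\beta^t\psi\|<\infty$ for all $s>0$ and all rapidly decreasing $\psi$.
\item $U_\beta$ has pure point spectrum, and every eigenfunction is $O(e^{-\gamma|y|})$.
\end{enumerate}
If $\tau/2\pi$ is Diophantine of exponent $\nu$, then $\mathcal E$ can be taken of Hausdorff dimension zero, and
\begin{equation}\label{eq:mean}
\bE\,Q_\beta(x,y)\le C\exp\big(-c|x-y|^{1/(6\nu)}\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $a=1/(6\nu)$ in the Diophantine case and $a=1/6$ otherwise. Let $N$ run through the powers of $2$ and put $r:=e^{-N^a}$. Let $\mathcal E_N$ be the set of $\beta$ for which $\spec U_{\Lambda_0}$ is at distance less than $2r$ from $\spec U_{\Lambda_+}\cup\spec U_{\Lambda_-}$.

By lemma \ref{lem:wegner} below, $\mathcal E_N$ is covered by $CN^3$ intervals of length $Cr$. Since $\sum_NN^3r^s<\infty$ for every $s>0$, the set $\limsup_N\mathcal E_N$ has Hausdorff dimension zero. Take this set for $\mathcal E$. In the non-Diophantine case add the null set from proposition \ref{pro:disc}.

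Suppose that $\beta\notin\mathcal E_N$ and that (\ref{eq:regular}) holds for the three intervals. Every $z\in\bT$ is then at distance at least $r$ from $\spec U_{\Lambda_0}$, or from both $\spec U_{\Lambda_\pm}$. By proposition \ref{pro:thouless},
\begin{equation}\label{eq:cover}
\bT=Z(\Lambda_0)\cup Z(\Lambda_+)=Z(\Lambda_0)\cup Z(\Lambda_-).
\end{equation}
Let $|x|\le N/2$ and $3N\le\pm y\le6N$. Since $|\mu_x^{e_y}|=|\mu_y^{e_x}|$, the bound (\ref{eq:measure}) gives
\begin{equation}\label{eq:Q}
Q_\beta(x,y)\le|\mu_x^{e_y}|(Z(\Lambda_0))+|\mu_y^{e_x}|(Z(\Lambda_\pm))\le Ce^{-3N/T}\le Ce^{-\gamma|y|}.
\end{equation}

For $\beta\notin\mathcal E$ this applies to all large $N$. Given $|y|\ge12|x|$, choose $N$ with $3N\le|y|<6N$. This proves the bound in 1, small $|y|$ being absorbed in $C_\beta$. It implies $\||X|^sU^te_x\|\le(12|x|)^s+C_{\beta,s}$, and the rest of 1 follows.

Let $\psi_c$ be the projection of $e_x$ on the continuous subspace. Then $|\bra e_y,U^t\psi_c\ket|^2\le Q_\beta(x,y)^2$, which is summable in $y$. By Wiener's theorem, the Ces\`aro means in $t$ of the left side tend to zero for each $y$. Summing over $y$ gives $\psi_c=0$, so the spectrum is pure point.

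Now let $U\psi=z\psi$ with $\psi(x)\ne0$. The measure $\mu_n^\psi$ is $\psi(n)$ times the point mass at $z$. By (\ref{eq:measure}), $z\notin Z(\Lambda_0)$ for large $N$. By (\ref{eq:cover}), $z$ belongs to both $Z(\Lambda_\pm)$. So (\ref{eq:measure}) gives $|\psi(y)|\le Ce^{-\gamma|y|}\|\psi\|$ for $3N\le|y|\le6N$. This proves 2.

In the Diophantine case, (\ref{eq:regular}) holds for all $\beta$ once $N$ is large. Hence (\ref{eq:Q}) gives $\bE Q_\beta(0,y)\le Ce^{-\gamma|y|}+CN^3e^{-N^a}$ for $3N\le|y|<6N$. Since $Q_\beta(x,y)=Q_{\beta+x\tau}(0,y-x)$, we obtain (\ref{eq:mean}).
\end{proof}

\begin{lemma}\label{lem:wegner}
For $0<r<1$, the set of $\beta\in[0,2\pi]$ with $\dist(\spec U_{\Lambda_0},\spec U_{\Lambda_\pm})<2r$ is covered by $CN^3$ intervals of length $Cr$.
\end{lemma}

\begin{proof}
The family $U_\Lambda(\beta)=e^{-i\beta X}U_\Lambda(0)$ is analytic, and unitary for real $\beta$. Its eigenvalues can therefore be written as $e^{-i\vartheta_j(\beta)}$, with $\vartheta_j$ real analytic on $\bR$ and with analytic normalized eigenvectors $\psi_j$ \cite[Chapter II]{ka}. Differentiation gives $\vartheta_j'=\bra\psi_j,X\psi_j\ket\in[\min\Lambda,\max\Lambda]$.

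The difference $\vartheta$ between a branch for $\Lambda_0$ and a branch for $\Lambda_\pm$ thus satisfies $N\le|\vartheta'|\le8N$. If $|e^{i\vartheta}-1|<2r$, then $\dist(\vartheta,2\pi\bZ)<\pi r$. This confines $\beta$ to at most $8N+2$ intervals of length $2\pi r/N$. There are at most $CN^2$ pairs of branches.
\end{proof}

\begin{corollary}\label{cor:line}
Let $V$ be real analytic and $\tau/2\pi$ Diophantine. For every Schwartz function $\psi$ and every $s>0$, the evolution (\ref{eq:line}) satisfies
\[
\sup_{t\in\bZ}\big\||p|^s\,\mathcal U^t\psi\big\|_{L^2(\bR)}<\infty .
\]
\end{corollary}

\begin{proof}
The sequence $M_x:=\sup_{0\le b<1}|\widehat\psi(x+b)|$ decreases rapidly. The direct integral decomposition, Minkowski's inequality and $Q\le1$ give
\[
\big\||p|^s\,\mathcal U^t\psi\big\|\le\sum_xM_x\Big(\sum_y(1+|y|)^{2s}\int_0^1Q_{\tau b}(x,y)\,db\Big)^{1/2}.
\]
The integral is at most $C\,\bE Q_\beta(x,y)$. By (\ref{eq:mean}) the right side is at most $C_s\sum_xM_x(1+|x|)^s$.
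\end{proof}

\section{Appendix 1}

We prove lemma \ref{lem:apriori}. Put
\[
A_0:=\chi_++\chi_-K,\qquad A_1:=\chi_+K+\chi_-,\qquad\mathcal D:=zD_\beta\chi_++\bar zD_\beta^*\chi_- .
\]
Then (\ref{eq:A}) reads $A=A_0-\rho\mathcal DA_1$.

\emph{Step 1: $A_0$ is invertible.} This operator is block triangular, with diagonal blocks $1$ and the Toeplitz operator $\chi_-K\chi_-$. Split $V=V_1+V_2$ into its Fourier modes $k\ge0$ and $k<0$, and let $K_j:=e^{-iV_j}$. The operators $K_1^{\pm1}$ preserve the range of $\chi_+$, and $K_2^{\pm1}$ preserve the range of $\chi_-$. Hence $\chi_-K\chi_-=(\chi_-K_1\chi_-)(\chi_-K_2\chi_-)$. On the range of $\chi_-$ the factors have the inverses $\chi_-K_j^{-1}\chi_-$.

\emph{Step 2: reduction to a trace class operator.} With $K^0$ as in the proof of lemma \ref{lem:flux}, define
\[
W:=\chi_+K^0+\chi_-(K^0)^*,\qquad\Gamma:=(W^*\chi_+-\chi_-)(K-K^0)B^{-1},\qquad B_0:=BA_0^{-1}.
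\]
The operator $W$ is unitary, and multiplying out gives $A_1=WA_0+W\Gamma B$. By lemma \ref{lem:cut} and step 1,
\begin{equation}\label{eq:rows}
\|\Gamma e_n\|+\|B_0^*e_n\|\le Ce^{-\sigma|n|}.
\end{equation}
Let $\mathcal G:=(1-\rho\mathcal DW)^{-1}$ and $M:=B_0(\mathcal G-1)\Gamma$. Then $\mathcal GA=A_0-(\mathcal G-1)\Gamma B$, so that
\[
B_0\mathcal GA=(1-M)B .
\]
We may therefore take $\alpha_\rho:=\|(1-M)^{-1}\|\,\|B_0\mathcal G\|_2$. As $M$ is compact, $\|(1-M)^{-1}\|\ge1$. By Markov's inequality it suffices to show that, uniformly in $\rho$,
\begin{equation}\label{eq:goal}
\bE\|B_0\mathcal G\|_2^2\le\frac C{1-\rho},\qquad\bE\log\|(1-M)^{-1}\|\le C .
\end{equation}

\emph{Step 3: analyticity.} Substitute $z=\zeta u$ and $e^{-i\beta}=u^2$ with $\zeta,u\in\bT$. This surjective endomorphism of $\bT^2$ preserves Haar measure. The diagonal entries of $\mathcal D$ become
\[
\zeta e^{-i\tau n^2/2}\,u^{|2n+1|}\quad(n\ge0),\qquad\bar\zeta e^{i\tau n^2/2}\,u^{|2n+1|}\quad(n<0).
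\]
Only positive powers of $u$ occur, on both half lines. This is the reason for the choice (\ref{eq:A}).

Fix $\zeta$. Then $\mathcal D$ extends to a family of contractions which is analytic for $|u|<1$, strongly continuous for $|u|\le1$, and zero at $u=0$. By the Neumann series, each $\bra f,\mathcal Gf'\ket$ is analytic in the disc and continuous on its closure, and $\mathcal G(0)=1$. By (\ref{eq:rows}), $M(u)$ is analytic and continuous there in trace norm, with $M(0)=0$. Furthermore
\begin{equation}\label{eq:positive}
\mathcal G+\mathcal G^*-1=\mathcal G(1-\rho^2\mathcal D\mathcal D^*)\mathcal G^*\ge(1-\rho^2)\,\mathcal G\mathcal G^* .
\end{equation}
The left side is harmonic in $u$ and equals $1$ at the origin. Thus $\int\|B_0\mathcal G\|_2^2\,dl(u)\le\|B_0\|_2^2/(1-\rho^2)$, which gives the first bound in (\ref{eq:goal}).

\emph{Step 4: the determinant.} We first use Kolmogorov's argument. For a unit vector $f$, the function $h:=\bra f,(2\mathcal G-1)f\ket$ has positive real part by (\ref{eq:positive}), and $h(0)=1$. Hence $\int|h|^{1/2}dl\le\sqrt2\,\mathrm{Re}\int h^{1/2}dl=\sqrt2$. By polarization and homogeneity,
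\[
\int|\bra f,(\mathcal G-1)f'\ket|^{1/2}\,dl(u)\le C\|f\|^{1/2}\|f'\|^{1/2}
\]
for all $f,f'$. With (\ref{eq:rows}) this yields $\int\sum_{m,n}|M(m,n)|^{1/2}dl(u)\le C$. Next, $\log(1+s)\le\sqrt s$, and Jensen's inequality gives $\bra e_n,(M^*M)^{1/4}e_n\ket\le\|Me_n\|^{1/2}$. Therefore the singular values of $M$ satisfy
\[
\sum_j\log(1+s_j(M))\le\tr(M^*M)^{1/4}\le\sum_{m,n}|M(m,n)|^{1/2}.
\]

The Fredholm determinant $\det(1-M(u))$ is analytic in the disc, continuous on its closure, and equal to $1$ at the origin. By subharmonicity,
\[
\int\log|\det(1-M(u))|\,dl(u)\ge0 .
\]
In particular $1-M$ is invertible almost everywhere. For trace class $M$ one has $|\det(1-M)|\,\|(1-M)^{-1}\|\le\prod_j(1+s_j(M))$ \cite[Theorem V.5.1]{gk}. Take logarithms and integrate over $u$ and $\zeta$. This gives the second bound in (\ref{eq:goal}). \qed

\section{Appendix 2}

We prove proposition \ref{pro:disc}. Write $L:=|\Lambda|$ and let $t\ge1$. The function $f_t(\beta):=\bra e_0,U_\beta^te_0\ket=\sum_kc_ke^{ik\beta}$ satisfies $|f_t|\le1$. Since $\partial_\beta U=-iXU$, (\ref{eq:v}) gives
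\[
|f_t'|\le\sum_{s=1}^t\|XU^se_0\|\le\|v\|\,t^2 .
\]
The Cauchy--Schwarz inequality, applied separately to $|k|\le t^2$ and $|k|>t^2$, yields $\sum_k|c_k|\le Ct$. For $\xi=0$ and $\mathcal W=U^t$ all letters are unitary, so the error in (\ref{eq:trace}) is at most $t\|R\|_1$. Thus
\begin{equation}\label{eq:weyl}
|\tr U_\Lambda^t|\le\sum_k|c_k|\,\Big|\sum_{n\in\Lambda}e^{-it\varphi_\beta(n)+ikn\tau}\Big|+Ct .
\end{equation}
We combine this with the Erd\H os--Tur\'an inequality \cite{kn}, valid for all integers $m\ge1$:
\[
\disc(\Lambda)\le\frac Cm+C\sum_{t=1}^m\frac{|\tr U_\Lambda^t|}{tL}.
\]

1. The points $th\omega$, $0\le h\le H$, are separated modulo $1$ by at least $c(tH)^{-\nu}$. Hence $\sum_{h=1}^H\dist(th\omega,\bZ)^{-1}\le C(tH)^\nu\log(2H)$. For $t\le L^{1/\nu}$ take $H=\lfloor L^{1/\nu}/t\rfloor$ in (\ref{eq:vdc}). Then (\ref{eq:weyl}) gives
\[
L^{-1}|\tr U_\Lambda^t|\le Ct^{3/2}L^{-1/(2\nu)}(\log2L)^{1/2}.
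\]
With $m=\lfloor L^{1/(5\nu)}\rfloor$ we obtain $\disc(\Lambda)\le CL^{-1/(5\nu)}(\log2L)^{1/2}$, uniformly in $\beta$. Therefore $N^{1/(6\nu)}\disc(\Lambda)\to0$ uniformly.

2. As functions of $\beta$, the terms of the inner sum in (\ref{eq:weyl}) are orthonormal. Hence $\bE|\tr U_\Lambda^t|\le CtL^{1/2}$. With $m=\lfloor L^{1/4}\rfloor$ we get $\bE\disc(\Lambda)\le CL^{-1/4}$. For each of the three intervals, the sum of $N^{1/6}\disc(\Lambda)$ over $N=2^j$ thus has finite mean. Its terms tend to zero for almost every $\beta$. \qed

\end{document}
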